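# Integral geometry of isotropic spaces: independence of curvature and the quaternionic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of smooth valuations on a Riemannian manifold is canonically isomorphic to the algebra of fields of translation-invariant valuations on its tangent spaces. Hence the invariant valuations of any isotropic space form the same algebra as in its flat model, which answers a question of Solanes and Wannerer. The kinematic formulas agree up to a single Gauss–Bonnet term. We also obtain a Weyl principle for special holonomy, answering a question of Bernig, Fu, Solanes and Wannerer. Finally, we determine the algebras of Sp(n)-, Sp(n)U(1)- and Sp(n)Sp(1)-invariant valuations for all n. Together with the known flat cases, these results determine the algebra of invariant valuations and the constants in the global kinematic formulas of every isotropic space.

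## 1. Introduction

An *isotropic space* is a connected Riemannian manifold $M$ of dimension $N\ge2$ with a closed group $G$ of isometries that is transitive on the unit tangent bundle. Its invariant smooth valuations form a finite-dimensional algebra $\mathcal V(M)^G$ under the Alesker product. The kinematic formulas are encoded by the map
$$\operatorname{kin}_M:\mathcal V(M)^G\to\mathcal V(M)^G\otimes\mathcal V(M)^G,\qquad \operatorname{kin}_M(\mu)(A,B)=\int_G\mu(A\cap gB)\,dg .$$
The Haar measure is normalized so that $\{g:go\in A\}$ has measure $\operatorname{vol}A$, where $o\in M$. If $H$ is the stabilizer of $o$, the *flat model* of $M$ is $(T_oM,H\ltimes T_oM)$. We write $\operatorname{Val}^H$ and $\operatorname{kin}_0$ for its algebra and its kinematic operator.

Determining these structures is the central problem of algebraic integral geometry. The case $H=\mathrm{Spin}(9)$ was the motivation for Kotrbatý's octonion-valued forms [K].

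### Previous results

*Flat spaces.* Besides the classical case $\mathrm{SO}(N)$, the problem is solved for $\mathrm U(n)$ by Fu and Bernig–Fu [F, BF2], for $\mathrm{SU}(n)$, $\mathrm G_2$ and $\mathrm{Spin}(7)$ by Bernig [B3], and for $\mathrm{Spin}(9)$ by Kotrbatý–Wannerer [KW]. The remaining connected groups are $\mathrm{Sp}(n)$, $\mathrm{Sp}(n)\mathrm U(1)$ and $\mathrm{Sp}(n)\mathrm{Sp}(1)$. For these, Bernig [B2] found the dimensions. The algebra was known only for $n=1$ [B1] and for $\mathrm{Sp}(2)\mathrm{Sp}(1)$ [BS].

*Curved spaces.* Real space forms are classical. Bernig–Fu–Solanes [BFS] treated complex space forms, and Solanes–Wannerer [SW] treated $(S^6,\mathrm G_2)$ and $(S^7,\mathrm{Spin}(7))$. In each case a computation showed that $\mathcal V(M)^G\cong\operatorname{Val}^H$, and [SW] asks whether this always holds.

Bernig–Fu–Solanes–Wannerer [BFSW] explained the complex case by constructing a canonical copy of $\operatorname{Val}^{\mathrm U(n)}$ on every Kähler manifold. They asked for an analogue on quaternionic Kähler manifolds, and more generally for $G$-structures. The quaternionic and octonionic projective and hyperbolic spaces remained open.

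### New results

Let $\Gamma(M)$ be the algebra of smooth sections of the bundle $\operatorname{Val}^\infty(TM)$ of smooth translation-invariant valuations on the tangent spaces, with the fibrewise product. Alesker showed that $\Gamma(M)$ is the associated graded algebra of a filtration on $\mathcal V(M)$. We show that nothing is lost in passing to it.

**Theorem A.** *Every Riemannian manifold $M$ has a canonical isomorphism of filtered algebras*
$$\sigma:\mathcal V(M)\to\Gamma(M)$$
*that induces Alesker's isomorphism on associated graded algebras. It commutes with pull-back by totally geodesic isometric immersions, in particular by isometries.*

The map $\sigma$ is given by the closed formula (2) below.

For an isotropic space, write the Chern–Gauss–Bonnet integrand as $e_M\,d\mathrm{vol}$. Thus $e_M=\chi(M)/\operatorname{vol}(M)$ if $M$ is compact, and $e_M=0$ if $N$ is odd.

**Theorem B.** *For every isotropic space there is a canonical isomorphism of filtered algebras $\Psi:\operatorname{Val}^H\to\mathcal V(M)^G$ with $\Psi(\operatorname{vol})=\operatorname{vol}$ and*
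$$\operatorname{kin}_M(\Psi\phi)=(\Psi\otimes\Psi)\operatorname{kin}_0(\phi)-e_M\,\phi(\{0\})\,\operatorname{vol}\otimes\operatorname{vol}.$$
*If $e_M\ne0$, no choice of algebra isomorphism removes the last term.*

For example, the invariant valuations on $\mathbb OP^2$ and on $\mathbb OH^2$ form the 143-dimensional algebra presented in [KW]. Their kinematic formulas have the same constants as those of $\mathbb O^2$, apart from the last term. Here $e_M=11!/(2\pi^8)$ when the absolute sectional curvature ranges over $[1,4]$.

**Theorem C.** *There is a canonical isomorphism of filtered algebras $W:\Gamma(M)\to\mathcal V(M)$ that commutes with totally geodesic isometric immersions and sends the fibrewise intrinsic volumes $\mu_k$ to the Lipschitz–Killing valuations $\mu_k^M$.*

*Hence, for closed $H\subset \mathrm O(N)$, every $H$-structure on $M$ determines a subalgebra of $\mathcal V(M)$ that is isomorphic to $\operatorname{Val}^\infty(\mathbb R^N)^H$ and contains the Lipschitz–Killing algebra. For quaternionic Kähler manifolds, these copies of $\operatorname{Val}^{\mathrm{Sp}(n)\mathrm{Sp}(1)}$ are compatible with all quaternionic isometric immersions.*

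Theorem B reduces the problem to flat spaces. To describe the remaining flat cases, let $\mathcal S$ be the free supercommutative real algebra on an even generator $t$, three even vectors $X,Y,Z$, and two odd vectors $\xi,\eta$. Each vector has three components. Even generators have degree $1$ and odd generators have degree $\frac12$. Define two odd derivations by
$$\begin{array}{c|cccccc}&t&\xi&\eta&X&Z&Y\\\hline \nabla_1&0&X&Z&0&-t\xi&-2t\eta\\ \nabla_2&0&Z&Y&2t\xi&t\eta&0\end{array}$$
and put $\Delta=\nabla_1\nabla_2+t$.

The group $\mathrm{SL}_2(\mathbb R)$ fixes $t$, acts on $(\xi,\eta)$ by the standard representation, and acts on $(X,Z,Y)$ by its symmetric square. Put
$$P=\mathcal S^{\mathrm{SL}_2},\qquad Q=\mathbb R\oplus\Delta P.$$
The algebra $P$ contains
$$s_{\alpha\beta}=\xi_\alpha\eta_\beta+\xi_\beta\eta_\alpha,\qquad \Omega=\xi_1\eta_1\xi_2\eta_2\xi_3\eta_3,$$
$$m=Y\cdot(\xi\times\xi)-2Z\cdot(\xi\times\eta)+X\cdot(\eta\times\eta).$$
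Writing $\operatorname{adj}$ for the adjugate matrix, define symmetric $3\times3$ matrices $q,p,r$ and scalars $c,w$ by
$$q=\Delta s,\quad c=\Delta m,\quad p=\Delta(\operatorname{adj}s),\quad r=\Delta(ms),\quad w=\Delta\Omega .$$
In this order, their degrees are $2,3,3,4,4$. Note also that $t=\Delta1$.

Finally, for $\lambda\in\mathbb R$ and $x,y,z\in\operatorname{Im}\mathbb H=\mathbb R^3$, let
$$F=(\lambda^2+|z|^2)^2-2\big\langle(\lambda+z)\,x\,(\lambda-z),\,y\big\rangle+|x|^2|y|^2 .$$
For $f\in\mathcal S$, let $f^\natural$ be the differential operator with coefficients in $\bigwedge[\xi,\eta]$ obtained by substituting
$$t\mapsto\xi\cdot\eta+\partial_\lambda,\quad X\mapsto\xi\times\xi+2\partial_x,\quad Y\mapsto\eta\times\eta+2\partial_y,\quad Z\mapsto\xi\times\eta+\partial_z .$$

**Theorem D.**

**(a)** *$Q$ is a graded subalgebra of $P$. The element $t$ and the six entries of $q$ are algebraically independent. Over $\mathbb R[t,q]$, the module $Q$ is free of rank 16, with basis*
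$$1,\quad c,\quad p_{\alpha\beta},\quad r_{\alpha\beta},\quad w,\quad cw\qquad(\alpha\le\beta).$$

**(b)** *For each $n\ge1$ there is a surjective homomorphism of graded algebras $\Theta_n:Q\to\operatorname{Val}^{\mathrm{Sp}(n)}$, given by (7) below. These maps commute with restriction to smaller quaternionic spaces, and $\Theta_n$ is bijective in degrees less than $n$.*

**(c)** *If $f\in Q$ has degree less than $4n$, then $\Theta_nf=0$ if and only if $f^\natural F^{n-1}=0$. If $\beta\in P$ has degree $4n-1$, then $\Theta_n(\Delta\beta)=L\cdot\operatorname{vol}$, where*
$$L\cdot\Omega=|S^{4n-1}|\;\beta^\natural F^{n-1}.$$

**(d)** *Let $\mathrm{SO}(3)$ rotate the five vectors simultaneously. Then $\Theta_n$ maps $Q^{\mathrm{SO}(2)}$ onto $\operatorname{Val}^{\mathrm{Sp}(n)\mathrm U(1)}$, and $Q^{\mathrm{SO}(3)}$ onto $\operatorname{Val}^{\mathrm{Sp}(n)\mathrm{Sp}(1)}$. The algebra $Q^{\mathrm{SO}(3)}$ is free over $\mathbb R[t,\operatorname{tr}q,\operatorname{tr}q^2,\operatorname{tr}q^3]$, with basis*
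$$1,\quad c,\quad w,\quad cw,\quad\operatorname{tr}(pq^j),\quad\operatorname{tr}(rq^j)\qquad(j=0,1,2).$$

Part (c) describes all relations and gives the Poincaré pairing in closed form. The quaternionic kinematic formulas follow by inverting this pairing, as in (3).

Two limitations should be noted. The valuations $\Psi\phi$ are given by a finite procedure, but we do not expand them in curvature integrals. Also, Theorem C does not contain the compatibility with arbitrary Kähler embeddings proved in [BFSW].

## 2. Smooth valuations

We use the following facts from [A1, A2]; see [SW, §2] for a summary.

A smooth valuation on $M$ is a functional
$$A\mapsto\int_A\vartheta+\int_{\operatorname{nc}(A)}\omega$$
on compact submanifolds with corners. Here $\operatorname{nc}(A)$ is the normal cycle, $\vartheta$ is an $N$-form on $M$, and $\omega$ is an $(N-1)$-form on the cosphere bundle. Both forms are twisted by the orientation bundle of $M$.

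With the quotient topology, $\mathcal V(M)$ is a commutative Fréchet algebra with unit $\chi$. The product is local, and immersions induce continuous algebra homomorphisms. For a vector space $V$, the translation-invariant elements of $\mathcal V(V)$ form the graded algebra $\operatorname{Val}^\infty(V)=\bigoplus_{k=0}^N\operatorname{Val}_k^\infty(V)$.

There is a filtration $\mathcal V(M)=\mathcal V_0\supset\dots\supset\mathcal V_{N+1}=0$. A valuation $\mu$ lies in $\mathcal V_k$ if and only if $\mu(\exp_x\tau A)=o(\tau^{k-1})$ as $\tau\downarrow0$, for all $x\in M$ and $A\subset T_xM$. The formula
$$(\Lambda_k\mu)_x(A)=\lim_{\tau\downarrow0}\tau^{-k}\mu(\exp_x\tau A)$$
defines Alesker's isomorphism from $\mathcal V_k/\mathcal V_{k+1}$ onto the degree $k$ part of $\Gamma(M)$.

## 3. Proof of Theorem A

The idea is to make a valuation translation invariant by translating it by minus the Steiner point, with the substitution carried out in the Alesker algebra. Algebraically this is the Dixmier map for locally nilpotent derivations with a slice. We then use normal coordinates, as in the intrinsic symbol calculus of differential operators.

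Let $V$ be a Euclidean space with unit sphere $S$ and orthonormal basis $e_1,\dots,e_N$. Write points of its cosphere bundle as $(y,u)\in V\times S$. The Steiner point
$$\operatorname{st}(A)=\frac1{|S|}\int_{\operatorname{nc}(A)}y\,d\mathrm{vol}_S(u)$$
has components $\operatorname{st}_i\in\mathcal V(V)$. Classically, it is homogeneous of degree one, commutes with linear isometric embeddings, and satisfies $\operatorname{st}(A+y)=\operatorname{st}(A)+\chi(A)y$.

Put $(\partial_i\mu)(A)=\frac d{d\tau}\big|_0\mu(A+\tau e_i)$. Translations act by algebra automorphisms and the product is continuous. So the $\partial_i$ are commuting continuous derivations of $\mathcal V(V)$, and
$$\partial_i\operatorname{st}_j=\delta_{ij}\chi .$$
Call $\mu$ *polynomial* if $\partial^\alpha\mu=0$ for all large $|\alpha|$. For such $\mu$ define, using the Alesker product,
$$\pi(\mu)=\sum_\alpha\frac{(-\operatorname{st})^\alpha}{\alpha!}\cdot\partial^\alpha\mu .$$

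**Lemma 1.** *The map $\pi$ is an algebra homomorphism from the polynomial valuations to $\operatorname{Val}^\infty(V)$. It fixes $\operatorname{Val}^\infty(V)$, preserves degrees of homogeneity, and commutes with pull-back by linear isometric embeddings.*

*Proof.* Multiplicativity is the Leibniz rule. Differentiating the two factors in each summand gives
$$\partial_i\pi(\mu)=-\pi(\partial_i\mu)+\pi(\partial_i\mu)=0,$$
so $\pi(\mu)$ is translation invariant. If $\mu$ is translation invariant, only the term $\alpha=0$ survives. Multiplication by $\operatorname{st}_i$ raises the degree by one, and $\partial_i$ lowers it by one.

The terms with $|\alpha|=j$ add up to
$$\frac{(-1)^j}{j!}\sum_{i_1,\dots,i_j}\operatorname{st}_{i_1}\cdots\operatorname{st}_{i_j}\cdot\partial_{i_1}\cdots\partial_{i_j}\mu,$$
which does not depend on the basis. Given a subspace $E$, choose a basis adapted to it. The normal components of $\operatorname{st}$ restrict to zero on $E$, and the tangential components restrict to the Steiner point of $E$. Hence $\pi(\mu)|_E=\pi(\mu|_E)$. ∎

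Now let $\mu$ be a smooth valuation defined near $0\in V$, and let $h_\tau(y)=\tau y$. The valuation $h_\tau^*\mu$ is represented by pulling back the forms of $\mu$ under $(y,u)\mapsto(\tau y,u)$. On each bounded ball, these forms depend smoothly on $\tau$ up to $\tau=0$. We can therefore define
$$\mu^{(k)}=\frac1{k!}\frac{d^k}{d\tau^k}\Big|_{\tau=0}h_\tau^*\mu\in\mathcal V(V).$$

The forms representing $\mu^{(k)}$ are homogeneous polynomials of degree $k$ in $(y,dy)$. Thus $\mu^{(k)}$ is polynomial, is $k$-homogeneous, and depends continuously on $\mu$. Since $h_\tau^*$ is multiplicative,
$$(\mu\nu)^{(k)}=\sum_{i+j=k}\mu^{(i)}\nu^{(j)}.\tag{1}$$

By Lemma 1, $\pi(\mu^{(k)})$ lies in $\operatorname{Val}_k^\infty$, which is zero for $k>N$. By (1), the map $\mu\mapsto\sum_{k=0}^N\pi(\mu^{(k)})$ is therefore a continuous unital algebra homomorphism.

For $\mu\in\mathcal V(M)$ and $x\in M$, define
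$$\sigma(\mu)_x=\sum_{k=0}^N\ \sum_{|\alpha|\le k}\frac{(-\operatorname{st})^\alpha}{\alpha!}\cdot\partial^\alpha(\exp_x^*\mu)^{(k)}\ \in\operatorname{Val}^\infty(T_xM).\tag{2}$$
In a local orthonormal frame, the forms representing $\exp_x^*\mu$ depend smoothly on $x$. So $\sigma(\mu)$ is a smooth section, and $\sigma:\mathcal V(M)\to\Gamma(M)$ is an algebra homomorphism.

Suppose $\mu\in\mathcal V_k$. Then $(\exp_x^*\mu)^{(j)}=0$ for $j<k$, and $(\exp_x^*\mu)^{(k)}=(\Lambda_k\mu)_x$. The latter is translation invariant, so $\pi$ fixes it. Hence
$$\sigma(\mu)=\Lambda_k\mu+\text{terms of degree greater than }k .$$
Thus $\sigma$ is filtered and induces Alesker's isomorphism on each graded piece. The filtrations are finite, so $\sigma$ is an isomorphism.

A totally geodesic isometric immersion $f$ satisfies $f\circ\exp_x=\exp_{f(x)}\circ\,df_x$. By Lemma 1, $\sigma$ commutes with $f^*$. ∎

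## 4. Proof of Theorem B

We use the fundamental theorem of algebraic integral geometry in the form of [BFS, §2.3]; the flat and compact cases are due to [F, BF1] and [AB]. Write an invariant valuation as $a\operatorname{vol}+\int_{\operatorname{nc}}\omega$, with $\omega$ invariant. The theorem says that $\ell(\mu)=a$ is well defined, that the pairing $\ell(\mu\nu)$ on $\mathcal V(M)^G$ is nondegenerate, and that
$$\operatorname{kin}_M(\mu)=\sum_i\mu\nu_i\otimes\nu^i\tag{3}$$
for dual bases $(\nu_i),(\nu^i)$.

By the Chern–Gauss–Bonnet theorem, $\ell(\chi)=e_M$. In the flat model, the corresponding functional $\ell_0$ is the coefficient of $\operatorname{vol}$ in degree $N$.

We also need a simple family of automorphisms. In a commutative graded algebra concentrated in degrees $0,\dots,N$, any element $v=1+v_1+v_2+\cdots$ defines a map
$$D_v\Big(\sum_k\phi_k\Big)=\sum_kv^k\phi_k ,$$
where subscripts denote degrees. This map is multiplicative and induces the identity on the associated graded algebra. So it is a filtered automorphism.

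By Theorem A, $\sigma$ restricts to an isomorphism $\mathcal V(M)^G\to\Gamma(M)^G=\operatorname{Val}^H$, and $\sigma(\operatorname{vol})=\operatorname{vol}$. By nondegeneracy of the flat pairing, there is a unique $T\in\operatorname{Val}^H$ such that
$$\ell(\sigma^{-1}\phi)=\ell_0(T\phi)\qquad\text{for all }\phi.$$
Taking $\phi=\operatorname{vol}$ shows that $T_0=\chi$.

Choose $v=\chi+v_1+\dots+v_{N-1}\in\operatorname{Val}^H$ with
$$(Tv^{N-j})_j=0\qquad(1\le j\le N-1).$$
The left side is $(N-j)v_j$ plus an expression in $T,v_1,\dots,v_{j-1}$. So there is exactly one solution. Put $\Psi=\sigma^{-1}\circ D_v$.

If $\phi$ has degree $k$ with $0<k<N$, then
$$\ell(\Psi\phi)=\ell_0\big((Tv^k)_{N-k}\,\phi\big)=0.$$
Moreover $\Psi\chi=\chi$ and $\Psi\operatorname{vol}=\operatorname{vol}$. Therefore, for all $\phi$,
$$\ell(\Psi\phi)=\ell_0\big((\chi+e_M\operatorname{vol})\phi\big).$$

Let $(\phi_i),(\phi^i)$ be dual bases for $\ell_0$. Since $\operatorname{vol}^2=0$, the bases $\Psi((\chi-e_M\operatorname{vol})\phi_i)$ and $\Psi\phi^i$ are dual for $\ell$. By (3),
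$$\operatorname{kin}_M(\Psi\phi)=(\Psi\otimes\Psi)\operatorname{kin}_0(\phi-e_M\,\phi\cdot\operatorname{vol}).$$
This is the stated formula, because $\phi\cdot\operatorname{vol}=\phi(\{0\})\operatorname{vol}$ and $\operatorname{kin}_0(\operatorname{vol})=\operatorname{vol}\otimes\operatorname{vol}$.

Finally, (3) shows that $\ell$ is the counit of $\operatorname{kin}_M$. An algebra isomorphism intertwining $\operatorname{kin}_0$ and $\operatorname{kin}_M$ would preserve both unit and counit. This forces $e_M=\ell_0(\chi)=0$. ∎

## 5. Proof of Theorem C

We use three known results.

* The valuations $\mu_k^M$ commute with isometric immersions. They satisfy $\mu_k^M=c_k(\mu_1^M)^k$ with universal constants $c_k$. They are represented by forms whose coefficients are smooth functions of the covector and of the 2-jet of the metric. See [FW].
* For $j<N/2$, multiplication by $\mu_1$ is injective on $\operatorname{Val}_j^\infty$. This is part of the hard Lefschetz theorem [BB, A3].
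* For $k<N/2$, the $\mathrm{SO}(N)$-types of $\operatorname{Val}_k^\infty\otimes\mathbb C$ have multiplicity one. Their highest weights are exactly those $\lambda$ with $\lambda_i=0$ for $i>k$, $|\lambda_i|\ne1$ for all $i$, and $|\lambda_2|\le2$ [ABS].

**Lemma 2.** *Let $1\le k<N/2$. The degree $k$ component of $\sigma(\mu_1^M)$ equals $\mu_1\cdot v_{k-1}^M$ for a unique $v^M_{k-1}\in\Gamma(M)$ of degree $k-1$. Moreover $v_0^M=\chi$.*

*Proof.* Uniqueness follows from hard Lefschetz. In normal coordinates at $x$, put $g_\tau(y)=g(\tau y)$. Its Taylor series is
$$g_\tau\sim\delta+\sum_{j\ge2}\tau^jg_j,$$
where $g_j$ is a tensor with $j+2$ indices. Since $h_\tau^*g=\tau^2g_\tau$, we have $h_\tau^*\mu_1^g=\tau\mu_1^{g_\tau}$. For $k=1$ this gives $v_0^M=\chi$.

For general $k$, it follows that $\pi((\mu_1^g)^{(k)})$ is a universal $\mathrm O(N)$-equivariant polynomial in the $g_j$, with values in $\operatorname{Val}_k^\infty$. It has weight $k-1$ when $g_j$ has weight $j$. A monomial of this weight with $d$ factors has $2d\le k-1$. It therefore has $k-1+2d\le2k-2$ tensor indices.

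Hence only types with $\sum_i|\lambda_i|\le2k-2$ occur. No entry of such a $\lambda$ has absolute value one, so $\lambda$ has at most $k-1$ nonzero entries. Thus it also occurs in $\operatorname{Val}_{k-1}^\infty$.

By injectivity and multiplicity one, multiplication by $\mu_1$ maps each of these types in degree $k-1$ onto the same type in degree $k$. This gives $v_{k-1}^M$ at each point. It is smooth in $x$ because only a fixed finite set of types is involved. ∎

For arbitrary $M$ and $k$, define $v_{k-1}^M$ by restricting $v_{k-1}^{M\times\mathbb R^d}$, with $d>2k$. By Theorem A and the uniqueness in Lemma 2, the result does not depend on $d$ and commutes with totally geodesic isometric immersions.

The section $v=\sum_jv_j^M$ satisfies $\sigma(\mu_1^M)=\mu_1v$. Therefore
$$W=\sigma^{-1}\circ D_v$$
is a filtered algebra isomorphism with the required naturality, and $W(\mu_1)=\mu_1^M$. Taking powers gives $W(\mu_k)=\mu_k^M$.

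An $H$-structure turns each element of $\operatorname{Val}^\infty(\mathbb R^N)^H$ into an element of $\Gamma(M)$, multiplicatively and injectively. Applying $W$ gives the asserted subalgebra. Finally, quaternionic submanifolds of quaternionic Kähler manifolds are totally geodesic [G], which gives the last assertion. ∎

## 6. A calculus on the sphere

This section recasts the Bernig–Fu convolution formula [BF1] and the Bernig–Bröcker kernel theorem [BB] in a form that does not depend on the dimension. For related uses of double forms, see [Be, BFSW].

Let $S\subset V$ be the unit sphere, with position vector $u$. Let $\mathcal D$ be the algebra of smooth sections of $\bigwedge(T^*S\oplus T^*S)$. Let $\theta_1,\theta_2$ be the two copies of $du$. They are $V$-valued, with anticommuting components. Put $t=\langle\theta_1,\theta_2\rangle$, so that
$$\langle\theta_i,\theta_j\rangle=\epsilon_{ij}t,$$
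where $\epsilon$ is antisymmetric and $\epsilon_{12}=1$.

The group $\mathrm{SL}_2(\mathbb R)$ acts on the pair $(\theta_1,\theta_2)$. Its invariants form an algebra $\mathcal P=\bigoplus_k\mathcal P^k$, where $\mathcal P^k$ has bidegree $(k,k)$.

For a local orthonormal frame $(e_a)$ of $TS$, put $\theta_i^a=\langle\theta_i,e_a\rangle$. Let $[\beta]$ be the coefficient of $\prod_a\theta_1^a\theta_2^a$ in $\beta$, and write $\int\beta=\int_S[\beta]\,d\mathrm{vol}_S$.

The Levi-Civita connection defines odd derivations $\nabla_i=\sum_a\theta_i^a\nabla_{e_a}$. The Hessian of a linear function $f$ on $S$ is $-f$ times the metric, so
$$\nabla_iu=\theta_i,\qquad\nabla_i\theta_j=-\epsilon_{ij}\,t\,u,\qquad\nabla_it=0.\tag{4}$$
Put $\Delta=\nabla_1\nabla_2+t$. For a function $h$, we have $\Delta h=\sum_{a,b}(\nabla^2h+h\,\mathrm{id})_{ab}\,\theta_1^a\theta_2^b$.

**Lemma 3.** *For $\beta,\gamma\in\mathcal P$, we have $\Delta\beta\in\mathcal P$ and*
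$$\nabla_i\Delta\beta=0,\qquad\Delta(\beta\,\Delta\gamma)=\Delta\beta\,\Delta\gamma,\qquad\int\beta\,\Delta\gamma=\int\gamma\,\Delta\beta .$$

*Proof.* Let $E_{ij}\in\mathfrak{sl}_2$ act by $E_{ij}\theta_k=\epsilon_{jk}\theta_i+\epsilon_{ik}\theta_j$. Checking on functions and on the $\theta_k$ gives
$$\nabla_i\nabla_j+\nabla_j\nabla_i=-tE_{ij},\qquad[E_{ij},\nabla_k]=\epsilon_{jk}\nabla_i+\epsilon_{ik}\nabla_j .$$
Up to the factor $t$, these are the relations of $\mathfrak{osp}(1|2)$.

For invariant $\beta$, they show that $\Delta\beta=\frac12(\nabla_1\nabla_2-\nabla_2\nabla_1)\beta+t\beta$, which is invariant. They also give
$$\nabla_1\Delta\beta=-\tfrac t2E_{11}\nabla_2\beta+t\nabla_1\beta=0 .$$
By invariance, $\nabla_2\Delta\beta=0$ as well. The second identity now follows from the Leibniz rule.

For the third, $[\nabla_i\psi]$ is a divergence for every $\psi\in\mathcal D$. Integrate by parts twice and use $\nabla_2\nabla_1\beta=-\nabla_1\nabla_2\beta$. ∎

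Let $\mathcal K_+$ be the set of smooth convex bodies of positive curvature, and write $h_K$ for the support function of $K$. By Knoerr's refinement [Kn] of Alesker's irreducibility theorem, the valuations $\operatorname{vol}(\,\cdot+A)$ with $A\in\mathcal K_+$ span $\operatorname{Val}^\infty(V)$. The convolution of [BF1] is determined by
$$\phi*\operatorname{vol}(\,\cdot+A)=\phi(\,\cdot+A).$$

For $\beta\in\mathcal P$ and $K\in\mathcal K_+$, put
$$\phi_\beta(K)=\int\beta\,e^{\Delta h_K}.$$

**Proposition 4.** *Let $1\le k\le N$ and $\beta\in\mathcal P^{k-1}$.*

**(a)** *The assignment $\beta\mapsto\phi_\beta$ maps $\mathcal P^{k-1}$ onto $\operatorname{Val}_{N-k}^\infty$.*

**(b)** *If $E\subset V$ has dimension $k$ and unit sphere $S(E)$, then*
$$\phi_\beta|_{E^\perp}=\Big(\int_{S(E)}\beta|_{S(E)}\Big)\operatorname{vol}_{E^\perp}.$$

**(c)** *If $\phi_\beta=0$, then $\Delta\beta=0$. The converse holds for $k<N$.*

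**(d)** *For all $\gamma\in\mathcal P$, we have $\phi_\beta*\phi_\gamma=\phi_{\beta\Delta\gamma}$.*

*Proof.* (a) The elements of $\operatorname{Val}_{N-k}^\infty$ are the integrals over the normal cycle of translation-invariant forms $\omega$ of bidegree $(N-k,k-1)$ on $V\times S$.

The normal cycle of $K\in\mathcal K_+$ is parametrized by its normal vector. The differential of this parametrization is $v\mapsto(Rv,v)$, where $R=\nabla^2h_K+h_K\,\mathrm{id}$. So $\omega$ pulls back to a combination of the $(N-k)$-minors of $R$ with smooth coefficients, and every such combination occurs.

These combinations are exactly the expressions $[\beta e^{\Delta h_K}]$ with $\beta$ of bidegree $(k-1,k-1)$. Since $[\,\cdot\,]$ and $\Delta h_K$ are $\mathrm{SL}_2$-invariant, we may replace $\beta$ by its invariant component.

(b) For a polytope $K\subset E^\perp$, only the piece $K\times S(E)$ of the normal cycle contributes, by bidegree. On this piece, $\omega$ equals the coefficient of the principal minor belonging to $E^\perp$. That coefficient is $[\beta|_{S(E)}]$.

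(c) For $k=N$, we have $\Delta\beta\in\mathcal P^N=0$. Suppose $j=N-k\ge1$. By polarization, $\phi_\beta=0$ if and only if
$$\int\beta\,\Delta h_1\cdots\Delta h_j=\int h_1\,\Delta\beta\,\Delta h_2\cdots\Delta h_j$$
vanishes for all smooth functions $h_1,\dots,h_j$. The equality here is Lemma 3. So $\Delta\beta=0$ implies $\phi_\beta=0$.

Conversely, $\phi_\beta=0$ gives $[\Delta\beta\,\Delta h_2\cdots\Delta h_j]=0$ pointwise. At a given point, $\Delta h$ is an arbitrary symmetric $(1,1)$-form. These forms generate the $\mathrm{SL}_2$-invariants, by the first fundamental theorem of invariant theory. The pairing $[\psi\psi']$ is nondegenerate on invariants, by complete reducibility. Hence $\Delta\beta=0$.

(d) For $A\in\mathcal K_+$, put
$$\gamma_A=h_A\int_0^1e^{\tau\Delta h_A}\,d\tau.$$
The first variation of volume gives $\operatorname{vol}(\,\cdot+A)=\operatorname{vol}+\phi_{\gamma_A}$. Lemma 3 gives $\Delta\gamma_A=e^{\Delta h_A}-1$. Therefore
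$$\phi_\beta*\phi_{\gamma_A}=\phi_\beta(\,\cdot+A)-\phi_\beta=\phi_{\beta\Delta\gamma_A}.$$
Any $\phi_\gamma$ has no component of degree $N$, so it is a finite combination $\sum_i a_i\phi_{\gamma_{A_i}}$. By (c), $\Delta\gamma=\sum_i a_i\Delta\gamma_{A_i}$. The claim follows by linearity. ∎

## 7. Proof of Theorem D

Let $V=\mathbb H^n$ and $N=4n$. Let $J_1,J_2,J_3=J_1J_2$ be the standard complex structures commuting with $\mathrm{Sp}(n)$.

### Invariant forms

Put
$$a_i^\alpha=\langle J_\alpha u,\theta_i\rangle,\qquad b_{ij}^\alpha=\langle J_\alpha\theta_i,\theta_j\rangle=b_{ji}^\alpha .$$
By (4),
$$\nabla_ia_j=b_{ij},\qquad\nabla_kb_{ij}=-t(\epsilon_{ki}a_j+\epsilon_{kj}a_i).$$
These are the formulas in the table of Section 1. Thus
$$(t,\xi,\eta,X,Z,Y)\mapsto(t,a_1,a_2,b_{11},b_{12},b_{22})$$
defines a homomorphism $\rho_n:\mathcal S\to\mathcal D^{\mathrm{Sp}(n)}$ that commutes with $\nabla_1$, $\nabla_2$ and $\mathrm{SL}_2$.

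**Lemma 5.** *The map $\rho_n$ is surjective, and it is injective in degrees at most $n-1$. Moreover, $\rho_nf=0$ if and only if $f^\natural F^{n-1}=0$. If $\beta$ has degree $4n-1$, then*
$$[\rho_n\beta]\,\Omega=\beta^\natural F^{n-1}.$$

*Proof.* Invariant forms are determined by their value at one point $u$, where
$$T_uS=\operatorname{span}(J_1u,J_2u,J_3u)\oplus\mathbb H^{n-1}.$$
Write $\theta_i=\sum_\alpha a_i^\alpha J_\alpha u+\zeta_i$ accordingly. Omitting $\rho_n$ from the notation, we get
$$t=\xi\cdot\eta+t',\quad X=\xi\times\xi+X',\quad Y=\eta\times\eta+Y',\quad Z=\xi\times\eta+Z'.\tag{5}$$
The ten primed forms are defined like the unprimed ones, with $\zeta_i$ in place of $\theta_i$.

The stabilizer $\mathrm{Sp}(n-1)$ fixes $\xi$ and $\eta$. By the first fundamental theorem for the symplectic group, its invariants in $\zeta_1,\zeta_2$ are generated by the primed forms. This proves surjectivity.

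Write the vector of the ten primed forms as $b'=b_1'+\dots+b_{n-1}'$, according to the summands of $\mathbb H^{n-1}$. Let $g$ be a homogeneous polynomial of degree $d\le n-1$ in ten variables. Consider the part of $g(b')$ that is quadratic in each of the first $d$ summands. It is $d!$ times the polarization of $g$ at $b'_1,\dots,b_d'$. The ten components of each $b_l'$ are linearly independent, so this part vanishes only if $g=0$. Together with (5), this proves injectivity in the stated range.

Next put
$$\psi=\lambda t'+\tfrac12x\cdot X'+\tfrac12y\cdot Y'+z\cdot Z'.$$
Identify one summand with $\mathbb H$ so that the $J_\alpha$ act by left multiplication. On it, the top coefficient of $e^\psi$ is the Pfaffian of the real $8\times8$ matrix
$$\begin{pmatrix}-x&\lambda-z\\-(\lambda+z)&-y\end{pmatrix}.$$
Left multiplication by an imaginary quaternion $v$ has Pfaffian $|v|^2$. For $x\neq0$, the Schur complement formula therefore gives
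$$|x|^2\,\Big|\,y-\frac{(\lambda+z)x(\lambda-z)}{|x|^2}\Big|^2=F .$$

So the top coefficient on $\mathbb H^{n-1}$ is $[e^\psi]'=F^{n-1}$. Differentiating, for every polynomial $g$ we obtain
$$[g(t',X',Y',Z')\,e^\psi]'=g(\partial_\lambda,2\partial_x,2\partial_y,\partial_z)F^{n-1}.\tag{6}$$

The top-coefficient pairing is nondegenerate on $\mathrm{Sp}(n-1)$-invariants, and the Taylor coefficients of $e^\psi$ span these invariants. Hence $g(t',X',Y',Z')=0$ if and only if (6) vanishes identically. Applying this to each coefficient of $f$ with respect to $\xi,\eta$, after the substitution (5), gives the description of the kernel.

If $\beta$ has degree $4n-1$, the coefficient of $\Omega$ in $\beta^\natural$ has order $4n-4=\deg F^{n-1}$. All other coefficients have larger order and annihilate $F^{n-1}$. So (6) gives the last assertion. ∎

Taking $n$ large in Lemma 5 shows that $\Delta P\subset P$, and that $\Delta(\beta\Delta\gamma)=\Delta\beta\,\Delta\gamma$ holds for $\beta,\gamma\in P$. Hence $Q$ is a graded subalgebra of $P$.

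### Parts (b) and (c)

Since $-1\in\mathrm{Sp}(n)$, all invariant valuations are even. An even valuation $\phi$ of degree $k$ is determined by its Klain function, defined on $k$-planes by $\phi|_E=\operatorname{Kl}_\phi(E)\operatorname{vol}_E$ [Kl].

The Alesker–Fourier transform $\mathbb F$ is an $\mathrm O(N)$-equivariant involution of the even smooth valuations. By [A3, BF1], it satisfies
$$\operatorname{Kl}_{\mathbb F\phi}(E)=\operatorname{Kl}_\phi(E^\perp),\qquad\mathbb F(\phi*\phi')=\mathbb F\phi\cdot\mathbb F\phi' .$$

Define $\Theta_n(1)=\chi$ and $\Theta_n(\Delta\beta)=\mathbb F\phi_{\rho_n\beta}$. If $\beta\in P$ has degree $k-1<4n$, Proposition 4(b) gives
$$\operatorname{Kl}_{\Theta_n(\Delta\beta)}(E)=\int_{S(E)}(\rho_n\beta)|_{S(E)} .\tag{7}$$
The right side depends only on the restrictions to $E$ of the metric and the three Kähler forms. So the valuations $\mathbb F\phi_{\rho_n\beta}$ are compatible with restriction to smaller quaternionic spaces.

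If $\Delta\beta=0$, these valuations vanish for large $n$ by Proposition 4(c), and hence for all $n$. Thus $\Theta_n$ is well defined. It is multiplicative by Proposition 4(d).

By Proposition 4(a) and averaging, every invariant valuation of degree less than $N$ is $\phi_\gamma$ for an $\mathrm{Sp}(n)$-invariant $\gamma\in\mathcal P$. By Lemma 5 and complete reducibility for $\mathrm{SL}_2$, such a $\gamma$ lies in $\rho_nP$. So $\Theta_n$ is surjective.

In degrees less than $4n$, Proposition 4(c) shows that $\Theta_nf=0$ if and only if $\rho_nf=0$. Lemma 5, together with (7) for $E=V$, now gives the rest of (b) and all of (c).

### Part (a)

We first show that the sixteen elements satisfy no nontrivial relation whose coefficients are polynomials in $t$ and $q$. Since $t$ is not a zero divisor in $\mathcal S$, it suffices to show this modulo $t$, for polynomials in $q$.

Modulo $t$, we have
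$$\nabla_1=X\cdot\partial_\xi+Z\cdot\partial_\eta,\qquad\nabla_2=Z\cdot\partial_\xi+Y\cdot\partial_\eta,\qquad\Delta=\nabla_1\nabla_2.$$
This gives
$$q=2ZZ^T-XY^T-YX^T,\qquad c=6\det(X,Y,Z).$$
The values of $q$ fill an open set of symmetric matrices, so its six entries are algebraically independent.

Now sort by degree in $(\xi,\eta)$ and by parity in $(X,Y,Z)$. Multiplication by an entry of $q$ preserves both.

| degree in $(\xi,\eta)$ | 0 | 2 | 4 |
|---|---|---|---|
| even | $1$ | $p_{\alpha\beta}$ | $w$ |
| odd | $c$ | $r_{\alpha\beta}$ | $cw$ |

It therefore suffices to find one value of $(X,Y,Z)$ at which $w\ne0$, the six $p_{\alpha\beta}$ are linearly independent, and the six $r_{\alpha\beta}$ are linearly independent.

For this computation only, write $x_\alpha=\partial/\partial\xi_\alpha$ and $y_\alpha=\partial/\partial\eta_\alpha$. For a symmetric matrix $C$, put
$$B_C=\sum_{\alpha,\beta} C_{\alpha\beta}x_\alpha y_\beta,$$
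$$B_C'=CX\cdot(x\times x)+2\,CZ\cdot(x\times y)+CY\cdot(y\times y).$$
Then
$$\operatorname{tr}(C\operatorname{adj}s)=-6B_C\Omega,\qquad m\operatorname{tr}(Cs)=2B_C'\Omega .$$
By linearity and $\mathrm{SO}(3)$-equivariance, it is enough to check this for $C=\operatorname{diag}(0,0,1)$. In that case both sides of the first identity are $6\xi_1\eta_1\xi_2\eta_2$. Both sides of the second are
$$4\big(X_3\eta_1\eta_2-Z_3(\xi_1\eta_2-\xi_2\eta_1)+Y_3\xi_1\xi_2\big)\xi_3\eta_3 .$$

Take $(X,Y,Z)$ to be the standard basis of $\mathbb R^3$. Then $\nabla_1=x_1+y_3$ and $\nabla_2=x_3+y_2$. The map $B\mapsto B\Omega$ is a linear isomorphism $\bigwedge[x,y]\to\bigwedge[\xi,\eta]$. Hence $\nabla_1\nabla_2B\Omega=0$ if and only if $B$ vanishes after the substitution $y_3=-x_1$, $y_2=-x_3$.

Taking $B=1$ shows that $w\ne0$. Under the same substitution,
$$B_C\mapsto(C_{11}x_1+C_{12}x_2+C_{13}x_3)y_1+C_{23}x_1x_2-C_{22}x_2x_3+(C_{12}-C_{33})x_3x_1,$$
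$$\tfrac12B'_C\mapsto(-C_{22}x_1-C_{33}x_2+2C_{23}x_3)y_1+2C_{13}x_1x_2+C_{11}x_2x_3+(2C_{12}+C_{33})x_3x_1 .$$
Each expression vanishes only for $C=0$. This proves the independence.

The sixteen elements thus generate a free submodule of $Q$ with Hilbert series
$$\frac{1+7\tau^3+7\tau^4+\tau^7}{(1-\tau)(1-\tau^2)^6}=\frac{\tau^4-3\tau^3+6\tau^2-3\tau+1}{(1-\tau)^7(1+\tau)^3}.$$
By Bernig [B2, Theorems 1.1 and 1.2], the coefficient of $\tau^k$ on the right is $\dim\operatorname{Val}_k^{\mathrm{Sp}(n)}$ for $n\ge k$. By part (b), this is the dimension of the degree $k$ part of $Q$. So the submodule is all of $Q$.

### Part (d)

The group $\mathrm{Sp}(1)$ rotates $(J_1,J_2,J_3)$, and $\Theta_n$ is equivariant for this action. Taking invariants under a compact group preserves surjectivity, which gives the first assertion.

By (a), an element of $Q^{\mathrm{SO}(3)}$ has a unique expression
$$f_1+f_2c+f_3w+f_4cw+\operatorname{tr}(Cp)+\operatorname{tr}(C'r).$$
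Here the $f_i$ are invariant polynomials in $(t,q)$, and $C,C'$ are equivariant polynomials with values in symmetric matrices. Classically, the invariant polynomials form the ring $\mathbb R[t,\operatorname{tr}q,\operatorname{tr}q^2,\operatorname{tr}q^3]$, and the equivariant ones form a free module over it with basis $1,q,q^2$. This completes the proof of Theorem D. ∎

### An example

Let $H=\mathrm{Sp}(n)\mathrm{Sp}(1)$ with $n\ge2$, and omit $\Theta_n$ from the notation. Formula (7) gives $t=2\mu_1$. It also shows that $\kappa=\operatorname{tr}q$ has Klain function $4\pi\sum_\alpha\langle J_\alpha v_1,v_2\rangle^2$ on the plane with orthonormal basis $v_1,v_2$.

Put $\kappa_0=\kappa-\frac6{N-1}t^2$. Theorem D(c) yields
$$\frac{\ell_0(t^N)}{|S^{N-1}|}=(N-1)!,\qquad\ell_0(t^{N-2}\kappa_0)=0,\qquad\frac{\ell_0(t^{N-4}\kappa_0^2)}{|S^{N-1}|}=\frac{24N(N-4)\,(N-4)!}{N-1}.$$
So the component of $\operatorname{kin}_0(\chi)$ of bidegree $(2,N-2)$ is
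$$\frac1{|S^{N-1}|}\left(\frac{t^2\otimes t^{N-2}}{(N-1)!}+\frac{(N-1)\,\kappa_0\otimes t^{N-4}\kappa_0}{24N(N-4)\,(N-4)!}\right).$$
By Theorem B, the same constants appear in the principal kinematic formulas of $\mathbb HP^n$ and $\mathbb HH^n$.
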